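\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\mo}{\mathsf{m}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\let\eps=\varepsilon

\title[Resolution into Moser bubbles]{Resolution into Moser bubbles for the 2D energy critical wave equation, without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the solutions of the focusing equation $\Box u+mu=ue^{u^2}$ in the plane which blow up in finite time and stay bounded in the energy space. No assumption is made on their symmetry, sign or size. Along a set of times of logarithmic density one, such a solution is the sum of a regular solution, of finitely many Lorentz contracted Moser functions, and of a remainder which tends to zero in the energy space. Thus, among all the profiles that describe the lack of compactness of the Trudinger--Moser embedding, the dynamics selects a single one, and the concentrated rest energy is quantized. The proof adds up Pohozaev inequalities in moving tubes over all scales and shows that almost all of them are equalities.
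\end{abstract}

\keywords{Trudinger--Moser inequality, lack of compactness, wave equation, type II blow-up, soliton resolution.}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The critical embedding and Moser's functions}

In two dimensions, the largest growth that the Dirichlet integral can control is exponential \cite{M}. We use this fact in the form given by Adachi and Tanaka \cite{AT}:
\begin{equation}\label{TM}
\int_{\R^2}\big(e^{\phi^2}-1\big)\,dx\le C\|\phi\|_{L^2}^2\qquad\text{if }\phi\in H^1(\R^2),\ \|\nabla\phi\|_{L^2}\le1 .
\end{equation}
The resulting embedding of $H^1$ into an Orlicz space is not compact, even locally. The standard counterexample is Moser's family
$$
\mo_\alpha(x)=\sqrt{2\alpha}\;\mathbf L\Big(\frac{-\log|x|}{\alpha}\Big),\qquad \mathbf L(y)=\min(y_+,1),\qquad\alpha\to\infty,
$$
normalized here by $\|\nabla\mo_\alpha\|_{L^2}^2=4\pi$.

Bahouri, Majdoub and Masmoudi \cite{BMM1,BMM2} described this lack of compactness. A weakly null sequence in $H^1$ which is compact at infinity is, up to a remainder small in the Orlicz norm, a possibly infinite sum of terms
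\begin{equation}\label{BMM}
\sqrt{2\alpha_n}\;\Psi\Big(\frac{-\log|x-x_n|}{\alpha_n}\Big).
\end{equation}
Here $\alpha_n\to\infty$ is a scale, $x_n$ is a core, and the profile $\Psi$ is any function with $\Psi'\in L^2$ which vanishes on $\R^-$. Their stated motivation was the study of equations with exponential growth. This raises the question of which concentrations \eqref{BMM} a solution can produce.

\subsection{Development on wave equations with exponential growth}

We fix $m\in\R$ and consider real solutions of
\begin{equation}\label{NLW}
\Box u:=\partial_t^2u-\Delta u=g(u),\qquad g(u)=ue^{u^2}-mu,\qquad x\in\R^2,
\end{equation}
with $\vec u=(u,\partial_tu)$ continuous in $H^1\times L^2$. The conserved energy is
$$
E(u)=\frac12\int_{\R^2}\Big((\partial_tu)^2+|\nabla u|^2+mu^2-\big(e^{u^2}-1\big)\Big)\,dx .
$$
For the defocusing sign, global existence and scattering up to the Trudinger--Moser threshold are proved in \cite{IMM1,IMMN}, and Struwe \cite{St} proved global regularity for all smooth data. For the focusing sign blow-up occurs, and Ibrahim, Masmoudi and Nakanishi \cite{IMN} obtained the dichotomy between scattering and blow-up below the ground state energy. We know of no published description of concentration for \eqref{NLW} at large energy.

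For the energy critical power in dimension $d\ge3$, this description is the object of the soliton resolution conjecture. The radial case is treated in \cite{DKM,JL}. Without symmetry, Duyckaerts, Jia, Kenig and Merle \cite{DJKM} proved that along a sequence of times a bounded solution decomposes into Lorentz transforms of stationary states. Grinis \cite{Gr} obtained a related result for wave maps.

These proofs rescale the solution and pass to the limit in the equation. Equation \eqref{NLW} has no scaling, and the energy of \eqref{BMM} is spread over about $\alpha_n$ dyadic scales, so that every rescaled limit loses all of it. Nor is it enough to know that a solution is almost stationary in the energy norm: Costa and Tintarev \cite{CT} showed that Palais--Smale sequences can develop many different profiles, whose energies are not quantized. Quantization is known for positive solutions of the elliptic and parabolic problems \cite{AS,Dr,LRS}, through pointwise estimates which are not available for waves. See also \cite{Ma} for the radial stationary problem.

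\subsection{Main result}

\begin{defi}
For $\ell\in\R^2$ with $|\ell|<1$, let $L_\ell$ be the linear map which multiplies $\ell$ by $(1-|\ell|^2)^{-1/2}$ and is the identity on $\ell^\perp$. The Moser bubble of scale $\alpha$ and velocity $\ell$ is
$$
\vec\mo_{\alpha,\ell}=\big(\mo_\alpha\circ L_\ell,\ -\ell\cdot\nabla(\mo_\alpha\circ L_\ell)\big).
$$
A set $\mathcal T\subset[0,T)$ has logarithmic density one if $\int_{\mathcal T\cap[0,T-h]}\frac{dt}{T-t}\sim|\log h|$ as $h\to0$.
\end{defi}

\begin{thm}\label{main}
Let $u$ be a solution of \eqref{NLW} whose maximal time of existence $T$ is finite, and assume that
$$
\sup_{0\le t<T}\|\vec u(t)\|_{H^1\times L^2}<\infty .
$$
Then there are a finite nonempty set $\Sigma\subset\R^2$, a solution $v$ defined for $t$ in a neighborhood of $T$, and a set $\mathcal T\subset[0,T)$ of logarithmic density one, with the following property. Every sequence $t_n\to T$ in $\mathcal T$ has a subsequence along which
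\begin{equation}\label{dec}
\vec u(t_n)=\vec v(t_n)+\sum_{j=1}^J\iota_j\,\vec\mo_{\alpha_n^j,\ell_j}(\cdot-x_n^j)+o(1)\quad\text{in }H^1\times L^2 .
\end{equation}
Here $\iota_j=\pm1$, $|\ell_j|<1$, and
$$
x_n^j=x^j-(T-t_n)\big(\ell_j+o(1)\big),\quad \{x^1,\dots,x^J\}=\Sigma,\quad\frac{\alpha_n^j}{|\log(T-t_n)|}\to\infty .
$$
The bubbles are pairwise orthogonal: for $j\ne k$,
\begin{equation}\label{orth}
\big|\log(\alpha_n^j/\alpha_n^k)\big|\to\infty\qquad\text{or}\qquad\frac{\log|x_n^j-x_n^k|}{\alpha_n^j}\to0 .
\end{equation}
Moreover,
\begin{equation}\label{quant}
E(u)=E(v)+\sum_{j=1}^J\frac{2\pi}{\sqrt{1-|\ell_j|^2}}\,.
\end{equation}
\end{thm}

\begin{rems}\quad\\
\noindent$\bullet$ The decomposition of \cite{BMM2} thus becomes rigid for solutions. The sum is finite, every profile is $\pm\mathbf L$, and the remainder vanishes in the energy norm and not only in the Orlicz norm.\\
\noindent$\bullet$ Theorem \ref{main} is the two dimensional counterpart of the finite time case of \cite{DJKM}. In dimension $d\ge3$ the bubbles range over an unclassified set of sign changing stationary states, and they need not have a fixed shape \cite{CHS}. Here there is one explicit bubble.\\
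\noindent$\bullet$ The height $\sqrt{2\alpha_n^j}$ of a bubble is much larger than the rate $\sqrt{2|\log(T-t)|}$ of the blow-up of $u''=g(u)$.\\
\noindent$\bullet$ We do not prove \eqref{dec} for all sequences of times, and $J$ and the velocities may a priori depend on the sequence.\\
\noindent$\bullet$ The equation $\Box u+u=u(e^{4\pi u^2}-1)$ is the case $m=2$ for $\sqrt{4\pi}\,u$. Appendix B checks that the hypothesis of the theorem is not empty.
\end{rems}

\subsection{Layout of the paper}

Section \ref{proof} contains the proof of Theorem \ref{main}. Appendix A proves two auxiliary estimates and Appendix B gives an example.

We write $\partial=(\partial_t,\nabla)$ and $B_r=B(0,r)$. Constants, including those in $\lesssim$ and $\approx$, may depend on $m$ and on the solution. We fix a positive primitive $G$ of $g$ such that
$$
G(u)\approx e^{u^2},\qquad g(u)=2uG(u)+O(1+|u|^3).
$$

\section{Proof of the main theorem}\label{proof}

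\subsection{The strategy}

We first reduce to almost stationary solutions. This part follows the plan of \cite{DJKM}. It uses the vector field of Sterbenz and Tataru \cite{STa}, and Struwe's observation \cite{St} that \eqref{TM} improves when one derivative is small.

To explain the second part, consider a radial stationary solution $u=\psi(-\log|x|)$ whose nonlinearity is concentrated where $u\simeq\sqrt{2\alpha}$, at distance about $e^{-\alpha}$ from the origin. Outside this region, the divergence theorem and the Pohozaev identity give
$$
2\pi\psi'=\int g(u),\qquad 2\pi\psi'^2=4\int G(u).
$$
Since $g\simeq2uG$, the slope is $\sqrt{2/\alpha}$, which is that of $\mo_\alpha$.

For a wave, the second identity compares quantities of size $1/\alpha$, while the kinetic energy is only known to be $o(1)$. We therefore write it as an inequality in a tube which follows the core, and we sum over all tubes and all scales. The errors are summable and the sum is saturated. This determines the profile. It also shows that the kinetic energy in the frame of a typical tube is $o(1/\alpha)$, which lets us pass from time averages to fixed times.

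\subsection{Extraction of the regular part}

Let $\mathcal C\subset H^1$ be compact. A function within distance $\eta$ of $\mathcal C$ is the sum of a function bounded in $L^2\cap L^\infty$ and of a function of $H^1$ norm at most $2\eta$. By \eqref{TM}, $\int(e^{p\phi^2}-1)$ is bounded on this neighborhood if $\eta\le\eta(p)$. Since
$$
|g(\phi)-g(\phi')|\lesssim|\phi-\phi'|\big(e^{2\phi^2}+e^{2\phi'^2}\big),
$$
the map $g$ is Lipschitz from this neighborhood to $L^2$, for an absolute $\eta$.

Picard iteration then gives local well-posedness (compare \cite{IMM2}), and the energy inequality gives uniqueness in light cones. There is $\eta_0>0$ such that the data within distance $\eta_0$ of any compact set have a common lifespan, and small data have long lifespans. As $\Box u$ is continuous in $L^2$, the multiplier identities below are justified by regularization.

\begin{lem}\label{regular}
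There are a finite nonempty set $\Sigma$ and a solution $v$ defined near $t=T$ such that $u=v$ where $\operatorname{dist}(x,\Sigma)>T-t$. For $x\in\Sigma$ and $r>0$,
\begin{equation}\label{conc}
\liminf_{t\to T}\|\vec u(t)-\vec v(t)\|_{(H^1\times L^2)(B(x,r))}\ge\eta_0 .
\end{equation}
\end{lem}

\begin{proof}
Let $\Sigma$ be the set of points near which $\vec u(t)$ does not converge strongly as $t\to T$. Near spatial infinity $u$ coincides with a small solution, hence converges. So $\Sigma\neq\emptyset$, since $u$ cannot be continued.

Let $\vec v_0$ be a weak limit of $\vec u(t_n)$, with $t_n\to T$. Suppose that the norm of $\vec u(t_n)-\vec v_0$ on $B(x,r)$ has lower limit less than $\eta_0$. Take a cut-off $\chi$ supported in this ball and equal to $1$ near $x$. For suitable large $n$, the solution with data $\vec v_0+\chi(\vec u(t_n)-\vec v_0)$ at time $t_n$ lives beyond $T$ and equals $u$ near $x$. Hence $x\notin\Sigma$.

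It follows that $\Sigma$ is finite, that $\vec v_0$ does not depend on the sequence, and that \eqref{conc} holds for the solution $v$ with $\vec v(T)=\vec v_0$. Uniqueness in cones gives the remaining assertion.
\end{proof}

We treat each point of $\Sigma$ separately. After a translation and a time reversal, and after replacing $u$ by $v$ in the other cones, $u$ is a solution on $(0,t_0]$, $v$ is a solution on $[0,t_0]$, and
$$
a:=u-v\ \text{ is supported in }\{|x|\le t\},\qquad\int_{B_t}\big(|\partial u|^2+G(u)\big)\,dx\le C .
$$
The bound on $G(u)$ comes from the conservation of energy. For every $p$, the integral of $|\partial v|^2+e^{pv^2}$ over $B_R$ tends to $0$ with $R$, uniformly in $t$. We decrease $t_0$ when needed, and we set
$$
r=|x|,\qquad y=x/t,\qquad S=\partial_t+y\cdot\nabla .
$$

\begin{lem}\label{first}
We have $\int_0^t\int_{B_{t'}}u^2G(u)\,dx\,dt'\le Ct$ and $\|a(t)\|_{L^2}=o(t)$ as $t\to0$.
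\end{lem}

\begin{proof}
Separating the cases $|u|\ge2|v|$ and $|u|<2|v|$, we get $a(g(u)-g(v))\ge cu^2G(u)-Ce^{5v^2}$. The first bound follows from
$$
\frac d{dt}\int aa_t=\int a_t^2-|\nabla a|^2+a\big(g(u)-g(v)\big),\qquad\Big|\int aa_t\Big|\le Ct .
$$
It implies $\int_0^t\|g(u)-g(v)\|_{L^1}=o(t)$. Since $\vec a(t)\to0$ in $L^1$, the function $a$ is the retarded potential of $g(u)-g(v)$. Hence $\|a(t)\|_{L^1}=o(t^2)$, and we conclude with Nash's inequality $\|a\|_{L^2}^2\lesssim\|a\|_{L^1}\|\nabla a\|_{L^2}$.
\end{proof}

\subsection{The Morawetz estimate}

For $\eps>0$ put $\tau=t+\eps$, $\rho=\sqrt{\tau^2-r^2}$ and
$$
X=\frac{\tau\partial_t+x\cdot\nabla}\rho,\qquad P[\phi]=\frac{\tau|\partial\phi|^2+2\phi_t\,x\cdot\nabla\phi}{2\rho}\ \ge\ \frac\tau{2\rho}\,|r^{-1}\partial_\theta\phi|^2 .
$$
The space-time divergence of $X$ is $2/\rho$, and
\begin{equation}\label{mor}
\partial_tP[\phi]+\operatorname{div}\Big(\frac{x}{2\rho}\big(|\nabla\phi|^2-\phi_t^2\big)-\nabla\phi\,X\phi\Big)=\Box\phi\,X\phi-\frac{(X\phi)^2}\rho .
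\end{equation}
We first show that the nonlinearity is harmless near the light cone.

\begin{lem}\label{outer}
There is $\delta>0$ such that $\int_{(1-\delta)t<r<t}e^{8u^2}dx\le C$ for all small $t$.
\end{lem}

\begin{proof}
Let $K$ be large. The constants below do not depend on $K$, and $\eps$ is small in terms of $K$. Set
$$
\Pi=\int_{B_t}\frac\tau\rho\,G(u),\qquad H=\int_{B_t}P[u]-\Pi .
$$
Then $H(\eps)\le C$ and $H\ge-\Pi\ge-C\sqrt{\tau/\eps}$.

Subtract \eqref{mor} for $v$ from \eqref{mor} for $u$ and integrate in $x$. There is no boundary term, and on $[\eps,K^2\eps]$ the terms in $v$ tend to $0$ with $\eps$. So on this interval $|H-\tilde H|\le1$, for a function $\tilde H$ such that
$$
\tilde H'\le-2\Pi/\tau\le2(\tilde H+1)/\tau .
$$
Thus $(\tilde H+1)/\tau^2$ is nonincreasing. Comparing the times $K\eps$ and $K^2\eps$ gives $\tilde H(K\eps)\ge-C$, and therefore $\int_\eps^{K\eps}\Pi\,dt/\tau\le C$. Choose $t_*\in[K\eps/2,K\eps]$ with $\Pi(t_*)\le C$. Then $\int P[a](t_*)\le C$.

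Let $\phi$ be the free wave with data $\vec a(t_*)$. By \eqref{mor}, $\int P[\phi]\le C$ for $t\in[t_*,K\eps]$. On the layer $\Omega_t=\{t-\eps<r<t\}$ we have $\tau/\rho\gtrsim\sqrt K$, so $\|r^{-1}\partial_\theta\phi\|_{L^2(\Omega_t)}\lesssim K^{-1/4}$. By Lemma \ref{aniso} we can fix $K$ so that $\int_{\Omega_t}e^{72\phi^2}\le C$.

The same lemma applies to $a-\phi$ as long as $\|\partial(a-\phi)\|_{L^2(\Omega_t)}$ is below an absolute constant. During that time $\int_{\Omega_t}e^{8u^2}\le C$, so the energy inequality in the layer gives
$$
\|\partial(a-\phi)\|_{L^2(\Omega_t)}\le\int_{t_*}^t\|g(u)-g(v)\|_{L^2(\Omega_{t'})}\,dt'\le CK\eps .
$$
By continuity these bounds hold up to $t=K\eps$. This proves the lemma with $\delta=1/K$.
\end{proof}

\begin{prop}\label{morawetz}
We have $\displaystyle\int_0^{t_0}\!\!\int_{B_t}\big((Sa)^2+G(u)\big)\frac{dx\,dt}t<\infty$.
\end{prop}

\begin{proof}
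By Lemma \ref{led}, $|\partial v|^2/t$ is integrable on $\{|y|<1-\delta/4\}$. Let $\bar v(t)$ be the mean of $(t',x')\mapsto v(tt',tx')$ against a fixed bump function supported near $(1,0)$. Then the suprema of $t|\bar v'|+t^2|\bar v''|$ over the dyadic intervals form a square summable sequence.

Let $\zeta(y)$ be a cut-off equal to $1$ for $|y|\le1-\delta/2$ and to $0$ for $|y|\ge1-\delta/3$. Let $\zeta_1(y)$ be equal to $1$ for $|y|\le1-\delta$ and to $0$ for $|y|\ge1-\delta/2$. Put $\tilde a=a+\zeta(v-\bar v)$. By Poincar\'e's inequality on dyadic blocks and Lemma \ref{outer},
$$
\Box\tilde a=\zeta_1g(u)+h,\qquad\iint\Big(th^2+\frac{|\partial(\tilde a-a)|^2}t\Big)dx\,dt<\infty .
$$
Since $\tilde a=u-\bar v$ on the support of $\zeta_1$, identity \eqref{mor} gives
\begin{multline*}
\frac d{dt}\int\Big(P[\tilde a]-\frac\tau\rho\zeta_1G(u)\Big)+\int\frac{(X\tilde a)^2+2\zeta_1G(u)}\rho\\
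=\int\Big(hX\tilde a-G(u)X\zeta_1-\frac\tau\rho\zeta_1g(u)\bar v'\Big).
\end{multline*}
We integrate from $\eps$ to $t_0$. The quantity under the time derivative is bounded above at $t=\eps$ and below at $t=t_0$, uniformly in $\eps$.

On the right, $|hX\tilde a|\le(X\tilde a)^2/(2\rho)+th^2$. By Lemma \ref{outer}, $G(u)/t$ is integrable on $\{1-\delta<|y|<1\}$, which controls the second term. The third term is at most
$$
\zeta_1G(u)/\rho+C\zeta_1\,t\,\bar v'^2(1+u^2)G(u),
$$
and the last function is integrable by Lemma \ref{first}. We conclude by letting $\eps\to0$.
\end{proof}

\subsection{Reduction to almost stationary solutions}

Let $\omega$ be a smooth function. Multiply $\Box a=g(u)-g(v)$ by $\omega(y)a/t$, and use Lemma \ref{first}, Proposition \ref{morawetz} and the bound
$$
\big|a(g(u)-g(v))-2u^2G(u)\big|\le\eta u^2G(u)+C_\eta e^{C_\eta v^2}\qquad(\eta>0).
$$
We obtain
\begin{equation}\label{nehari}
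\int_{e^{-s}}^{e^{1-s}}\!\!\!\int_{B_t}\omega(y)\Big(|\nabla a|^2-(y\cdot\nabla a)^2-2u^2G(u)\Big)\frac{dx\,dt}t\to0\quad\text{as }s\to\infty .
\end{equation}
Take $\omega$ supported in $\{|y|>1-\delta\}$ and use Lemma \ref{outer}. We see that outside a subset of $[e^{-s},e^{1-s}]$ of measure $o(1)$ for $dt/t$,
\begin{equation}\label{good}
\int_{B_t}\big((Sa)^2+G(u)\big)dx+\int_{|y|>1-3\delta/4}\big(|\nabla a|^2-(y\cdot\nabla a)^2\big)dx=o(1).
\end{equation}
The next lemma is the channel of energy argument of \cite{DJKM}.

\begin{lem}\label{norad}
If \eqref{good} holds along $t_n\to0$, then $\int_{|y|>1-\delta/2}|\partial a(t_n)|^2dx\to0$.
\end{lem}

\begin{proof}
Let $\phi$ be the free wave whose data at time $t_n$ are $\vec a(t_n)$, cut off smoothly between $|y|=1-3\delta/4$ and $|y|=1-\delta/2$ so as to keep the outer part. The quantity
$$
\int\Big(\frac t2|\partial\phi|^2+\phi_t\,x\cdot\nabla\phi+\frac12\phi\phi_t\Big)dx
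$$
is conserved, and it is $o(t_n)$ by \eqref{good} and Lemma \ref{first}. Integrating it in time gives
$$
\int_{t_n}^{t_0}\!\!\int(t-r)|\partial\phi|^2dx\,dt\le o(t_n)+\tfrac12\|\phi(t_n)\|_{L^2}^2=o(t_n).
$$
So the energy of $\phi$ in $\{t-r\ge\delta t_n/2\}$ tends to $0$ in time average.

In the layer $\{0<t-r<\delta t_n/2\}$, the energy of $\phi-a$ tends to $0$ by Lemma \ref{outer}, and that of $a$ tends to $0$ at each fixed time. Hence the conserved energy of $\phi$ tends to $0$.
\end{proof}

Inside the cone we pass to the Poincar\'e disc. For an integer $s$, define new coordinates $(t',x')$ by $t=e^{t'-s}$ and $y=2x'/(1+|x'|^2)$. \emph{From now on we drop the primes.} With
$$
\Lambda=\frac2{1-|x|^2},\qquad b=\nabla\log\frac{1+|x|^2}{1-|x|^2},\qquad V=\frac{4e^{2t-2s}}{(1+|x|^2)^2},
$$
equation \eqref{NLW} becomes
\begin{equation}\label{eq}
-\partial_\mu(\bA^{\mu\nu}\partial_\nu u)+\Lambda^2u_t=f,\qquad\bA(\xi,\xi)=|\xi'+b\xi_0|^2-\Lambda^2\xi_0^2,
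\end{equation}
where $f=Vg(u)$. We put $F=VG(u)$. Note that $|b|<\Lambda$, and that the density $e=\frac12|\nabla u|^2+\frac12(\Lambda^2-|b|^2)u_t^2-F$ satisfies
\begin{equation}\label{en}
\partial_te=\operatorname{div}\big(u_t(\nabla u+bu_t)\big)-\Lambda^2u_t^2-2F .
\end{equation}
In the old variables, $\partial_t$ is $tS$, the measure $V\,dx$ is $dx/\sqrt{1-|y|^2}$, and $|\nabla u|^2dx$ is $(|\nabla u|^2-(y\cdot\nabla u)^2)\,dx/\sqrt{1-|y|^2}$.

Let $D_0\Subset D_1\Subset D$ be the discs corresponding to $|y|<1-\delta$, $|y|<1-3\delta/4$ and $|y|<1-\delta/2$. Let $\Omega=[-3,4]\times D$. By Proposition \ref{morawetz}, the numbers $\int_\Omega F$ are summable in $s$. By Kronecker's lemma, $s\int_\Omega F\to0$ along a set of integers of density one. From now on $s\to\infty$ in this set. The results above give
\begin{gather}
\sup_t\int_D\big(|\partial u|^2+F\big)+\int_\Omega u^2F\le C,\label{H1}\\
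\int_\Omega\big(u_t^2+sF\big)+\int_{\Omega\cap\{x\notin D_0\}}u^2F\to0,\label{H2}\\
\int_0^1\!\!\int_D|\nabla u|^2\le M+o(1),\qquad M:=\int_0^1\!\!\int_{D_0}2u^2F .\label{H3}
\end{gather}
The last one is \eqref{nehari} with $\omega\ge0$ equal to $(1-|y|^2)^{-1/2}$ on $D$.

To measure the interaction of two bubbles, define
$$
\Theta(x,\alpha;x',\alpha')=\frac{\min(\alpha,\alpha',-\log|x-x'|)}{\sqrt{\alpha\alpha'}} .
$$
The heart of the paper is the following statement.

\begin{prop}\label{heart}
For all $t\in[0,1]$ outside a set of measure $o(1)$, there are $N\le C$, signs $\iota_j$, points $x_j\in D_0$ and scales $\alpha_j$ such that, uniformly in $t$,
$$
\Big\|\nabla\Big(u(t)-\sum_{j=1}^N\iota_j\mo_{\alpha_j}(\cdot-x_j)\Big)\Big\|_{L^2(D)}+\sum_j\frac s{\alpha_j}+\sum_{j\ne k}|\Theta(x_j,\alpha_j;x_k,\alpha_k)|=o(1).
$$
\end{prop}

\subsection{Extraction of the cores}

Let $\eps$ now be a negative power of $2$ which tends to $0$ so slowly that
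$$
\eps^{-100}\Big(\frac1s+\int_\Omega(u_t^2+sF)\Big)\to0,\qquad\text{and put }\ \kappa=\eps^{1/4},\quad\lambda=\log2 .
$$
For $z=(t,x)$ let $\alpha=\alpha(z)=u(z)^2/2$. Let $\mu$ be the measure $4\alpha F\,dz$ on $[0,1]\times D_0$. Its total mass is $M$.

Fix $\theta\ge0$ in $C_c^\infty(1,2)$ with $\int\theta(d)\,dd/d=1$. For $x\in D_1$ and $\sigma\ge s-1$, the mean of $u$ at distance $e^{-\sigma}$ from $z$ is
$$
\psi_z(\sigma)=\frac1{2\pi}\int u(t,x+e^{-\sigma}x')\,\theta(|x'|)\frac{dx'}{|x'|^2} .
$$
From \eqref{H1} and the inequalities of Jensen, Cauchy--Schwarz and Hardy,
\begin{equation}\label{psi}
\psi_z(\sigma)^2\le2\sigma+2s+C,\quad|\partial_z\psi_z(\sigma)|\le Ce^\sigma,\quad\int_{s-1}^\infty\Big(\psi_z'^2+\frac{\psi_z^2}{\sigma^2}\Big)d\sigma\le C .
\end{equation}

\begin{lem}
For every interval $I\subset[-2,3]$ of length at most $1$,
\begin{equation}\label{U}
\int_I\int_{D_1}\big(\alpha-s+\log|I|\big)_+F\le C|I| .
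\end{equation}
\end{lem}

\begin{proof}
Let $k^2=2(s-\log|I|)$, $k>0$, and $h=\operatorname{sgn}(u)(|u|-k)_+$. Since $h^2\le e^{u^2-k^2}$, we have $\|h(t)\|_{L^2(D)}\lesssim|I|$. Multiply \eqref{eq} by $h$ and by a cut-off adapted to $I\times D_1$, and use $hf\gtrsim(\alpha-k^2/2)_+F$.
\end{proof}

\begin{defi}
A point $z=(t,x)\in[0,1]\times D_0$ is a \emph{core point} if
\begin{equation}\label{R1}
\alpha\ge s/\eps,\qquad|\psi_z(\alpha)-u(z)|\le2\alpha^{1/4},
\end{equation}
and if, whenever $\kappa\le\beta\le\frac12$, $e^{-(1-\beta)\alpha}\le r\le e^{-s}$ and $|t'-t|\le r/\eps$,
\begin{equation}\label{R2}
\int_{B(x,\eps r)}|\partial u(t')|^2\ge c_0\beta .
\end{equation}
\end{defi}

\begin{lem}\label{cores}
If the constant $c_0$ is small enough, the points which are not core points have $\mu$-measure $o(1)$.
\end{lem}

\begin{proof}
By \eqref{H2}, $\mu(\alpha<s/\eps)=o(1)$. For an integer $j\ge s$ and fixed $t$, the function $x\mapsto u(z)-\psi_z(j)$ has bounded Dirichlet integral on $D_1$ and $L^2$ norm $O(e^{-j})$. After a cut-off, \eqref{TM} shows that its modulus exceeds $j^{1/4}$ on a subset of $D_0$ of area $O(e^{-2j-c\sqrt j})$. Where $j\le\alpha<j+1$ we have $\alpha F\lesssim je^{2j}$. Summing over $j$, we see that \eqref{R1} fails only on a set of measure $o(1)$.

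Let $\mathcal B$ be the union of the open subintervals of $[-1,2]$ on which the mean of $\int_D(u_t^2+F)$ exceeds $\eps^6$. By the maximal theorem, $|\mathcal B|=o(\eps)$. Put $r_0=e^{-(1-\kappa^3)\alpha}$. By \eqref{U}, the points $z$ satisfying \eqref{R1} for which $t$ lies in a component of $\mathcal B$ of length at least $r_0$ have measure $O(\kappa^{-3}|\mathcal B|)=o(1)$.

Let $z$ be any other point satisfying \eqref{R1}. The above mean is at most $\eps^6$ on every interval centered at $t$ with length in $[r_0,1]$. So there is $z_1=(t_1,x)$ with $|t_1-t|\le r_0$ and $\int_DF(t_1)\le\eps^6$. By \eqref{psi} and \eqref{R1},
$$
|\psi_{z_1}((1-\kappa^3)\alpha)|\ge(1-C\kappa^{3/2})|u(z)|,\qquad|\psi_{z_1}((1-\tfrac\beta2)\alpha)|\le(1-\tfrac\beta6)|u(z)| .
$$
By the Cauchy--Schwarz inequality, the Dirichlet integral of $u(t_1)$ on $B(x,2e^{-(1-\beta/2)\alpha})$ is $\gtrsim\beta$. This ball lies in $B(x,\eps r/2)$.

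Finally, integrate \eqref{en} from $t_1$ to $t'$ against a cut-off adapted to $B(x,\eps r)$. The localized energy changes by at most $C(\eps r)^{-1}(r/\eps)\eps^3=C\eps=o(\beta)$. Since $e\lesssim|\partial u|^2$, we obtain \eqref{R2}.
\end{proof}

\subsubsection*{Boxes}
A \emph{box} is a set $Q=I\times\square$, where $\square$ is a dyadic square of side $r=e^{-\sigma}\le e^{-s}$ and $I$ is a dyadic interval of length $r/\eps$. We write $I_Q$, $r_Q$, $\sigma_Q$ when necessary. A \emph{pair} $(z,Q)$ consists of a core point $z$ and a box $Q\ni z$ with $\sigma_Q\le\alpha(z)$.

Let $\PP$ be the measure on pairs given by $4\lambda F(z)\,dz$ times the counting measure. A core point belongs to $(1+O(\eps))\alpha/\lambda$ pairs, so $\PP$ has total mass $M+o(1)$.

A pair is \emph{central} if
$$
\kappa\alpha\le\sigma\le(1-\kappa)\alpha,\qquad\operatorname{dist}(x,\partial\square)\ge\kappa r,\qquad\operatorname{dist}(t,\partial I)\ge\kappa|I| .
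$$
Averaging over the translations of the dyadic grid, we fix one for which the other pairs have measure $O(\kappa)$. Let $Z_Q$ be the set of $z$ such that $(z,Q)$ is central, and put
$$
F_Q=\int_{Z_Q}F,\qquad f_Q=\int_{Z_Q}2uF .
$$
Let $\cQ$ be the family of boxes with $F_Q>0$. For each of them choose $z_Q=(t_Q,x_Q)\in Z_Q$. By \eqref{R2}, at most $C/\kappa$ boxes of $\cQ$ of a given size meet a given time slice. By \eqref{U},
\begin{equation}\label{FQ}
\int_{Z_Q\cap\{\sigma\le(1-\beta)\alpha\}}F\le\frac{C|I|}{\beta\sigma}\quad(\beta\ge\kappa),\qquad\text{and so}\quad F_Q\le\frac{C|I|}{\kappa\sigma} .
\end{equation}

We call a family $(R_Q)$ \emph{negligible} if $\sum_{\cQ}|R_Q|=o(1)$. To \emph{prune} $\cQ$ is to remove from it boxes for which the sum of the $F_Q$ is $o(1)$. By Chebyshev's inequality, a negligible family satisfies $R_Q=o(F_Q)$, uniformly in $Q$, after pruning. We shall prune finitely many times.

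\subsubsection*{Summation of the errors}
For $Q\in\cQ$ and $t\in I$, let $\nu_t$ be the probability measure on $B(x_Q,\eps r)$ proportional to $|\partial u(t)|^2$. For $h\ge0$ set
$$
W_Q[h]=\int_I\int_{B(x_Q,20r)}\int\frac{|x-x'|}r\,h(t,x)\,d\nu_t(x')\,dx\,dt .
$$
By \eqref{R2}, $d\nu_t\lesssim\kappa^{-1}|\partial u|^2dx'$. The point $(t,x')$ lies in one box of each size, and the sum of $|x-x'|/r$ over dyadic $r\ge|x-x'|/21$ is bounded. Therefore
$$
\sum_{\cQ}W_Q[h]\le\frac C\kappa\int_\Omega h .
$$
It follows that the family
$$
R_Q:=\kappa^3W_Q[|\partial u|^2]+\eps^{-3}W_Q[u_t^2+F]+r|I|
$$
is negligible. We prune so that $R_Q=o(F_Q)$.

In view of \eqref{FQ}, the integral of $|\partial u|^2$ over $I\times\{2\eps r\le|x-x_Q|\le20r\}$ is then $o(\kappa|I|)$. Comparing with \eqref{R2}, we find that for every core point $z$ with $t\in I$ and $\sigma_Q\le(1-\kappa)\alpha(z)$,
\begin{equation}\label{iso}
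|x-x_Q|\le10r\quad\Longrightarrow\quad|x-x_Q|\le3\eps r .
\end{equation}
In particular $Z_Q\subset I\times B(x_Q,3\eps r)$.

\begin{lem}\label{rest}
Let $Z_Q^c=(I\times B(x_Q,4r))\setminus Z_Q$. After pruning, $\int_{Z_Q^c}|f|=o\big(\sqrt{|I|F_Q}\big)$. This remains true if the sets $Z_Q$ are reduced by removing pairs of total measure $o(1)$.
\end{lem}

\begin{proof}
We first check that $(\int_{Z_Q^c}F)$ is negligible. The points with $|x-x_Q|\ge2\eps r$ contribute at most $R_Q$, and the others lie in $Q$. Those with $\alpha\le\sigma-\sqrt\sigma$ contribute $O(|I|e^{-2\sqrt\sigma})$, which is negligible.

Each remaining point is counted $O(\alpha)$ times. So the points which are not core points contribute $o(1)$ in total: use Lemma \ref{cores} and \eqref{H2}, together with \eqref{U} for the times outside $[0,1]$. A core point is counted only for pairs which are not central or were removed, and for $O(\sqrt\alpha)$ further boxes. This also gives $o(1)$.

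By \eqref{U} and the Cauchy--Schwarz inequality,
$$
\Big(\int_{Z_Q^c}|f|\Big)^2\lesssim\Big(|I|+\sigma\int_{Z_Q^c}F\Big)\int_{Z_Q^c}F .
$$
The boxes where $\sigma\int_{Z_Q^c}F>|I|$ satisfy $\sum|I|/\sigma=o(1)$. By \eqref{FQ}, their $F_Q$ add up to at most $C\beta+o(1)$ for each fixed $\beta>0$, so they can be pruned. One more pruning gives the result.
\end{proof}

\subsection{The Pohozaev inequality and its saturation}

Set
$$
\omega(d)=\frac1\lambda\int_{d/2}^d\theta(d')\frac{dd'}{d'},\qquad\chi(d)=\int_d^\infty\omega(d')\frac{dd'}{d'} .
$$
Then $\omega\ge0$ is supported in $[1,4]$, $\lambda\sum_k\omega(2^kd)=1$, and $\chi=1$ on $[0,1]$. Denote by $\omega_Q$ and $\chi_Q$ these functions evaluated at $|x-x_Q|/r$. The slope of $\psi_z$ at the scale of $Q$ is
$$
p_r(z)=\frac{\psi_z(\sigma)-\psi_z(\sigma-\lambda)}\lambda=\frac1{2\pi}\int\nabla u(t,x')\cdot\nabla_{x'}\chi\Big(\frac{|x'-x|}r\Big)dx' .
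$$
We put
$$
p_Q=p_r(z_Q),\qquad\cE_Q=\int_I\int\omega_Q|\nabla u|^2,\qquad q_Q(t)=\int f\,1_{Z_Q}\,dx .
$$
On $I\times B(x_Q,3\eps r)$, the quantities $r|\partial_tp_r|$ and $r|\nabla p_r|$ are bounded by constant multiples of the $L^2$ norms of $u_t$ and $\nabla u$ on $\{r/2\le|x-x_Q|\le5r\}$. Hence
\begin{equation}\label{osc}
|p_r(z)-p_Q|^2\lesssim\eps R_Q/|I|\qquad\text{on }I\times B(x_Q,3\eps r).
\end{equation}

We also fix a Calder\'on reproducing formula in time. Let $\varphi\in C_c^\infty(-\frac12,\frac12)$ be real, even, of mean zero, with $\int_0^\infty\hat\varphi(\rho)^2d\rho/\rho=1$. Define $\hat\Phi(\xi)=1-\int_0^1\hat\varphi(\rho\xi)^2d\rho/\rho$. Then $\Phi$ is smooth, supported in $[-1,1]$, and of integral one. With $\varphi_\rho=\rho^{-1}\varphi(\cdot/\rho)$ and the same notation for $\Phi$,
\begin{equation}\label{cald}
\Phi_{\rho_1}-\Phi_{\rho_2}=\int_{\rho_1}^{\rho_2}\varphi_\rho*\varphi_\rho\,\frac{d\rho}\rho .
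\end{equation}

\begin{lem}\label{local}
For $Q\in\cQ$ we have
\begin{gather}
\|\Phi_{r/20}*q_Q-2\pi p_Q\|_{L^1(I)}=o\big(|I||p_Q|+\sqrt{|I|F_Q}\big),\label{flux}\\
f_Q=(2\pi+o(1))|I|p_Q+o\big(\sqrt{|I|F_Q}\big),\label{flux2}\\
p_Qf_Q\le(1+o(1))\cE_Q+o(F_Q).\label{ineq1}
\end{gather}
Let $I'$ be the set of points of $I$ at distance at least $\kappa|I|/2$ from $\partial I$. There is a constant vector field $\bn=\partial_t+O(\eps^2)\cdot\nabla$, depending on $Q$, such that
\begin{equation}\label{ineq2}
4F_Q+c\,\cD_Q\le\cE_Q+o(F_Q),\qquad\cD_Q:=\int_{I'}\int_{B(x_Q,r)}(\bn u)^2 .
\end{equation}
\end{lem}

\begin{proof}
Let $t_1\in I$ be at distance at least $r$ from $\partial I$, and test \eqref{eq} with $\chi_Q(x)\Phi_{r/20}(t-t_1)$. The term $-\Delta u$ gives a time average of $2\pi p_r(t,x_Q)$, which is controlled by \eqref{osc}. All other terms on the left of \eqref{eq} contain $u_t$ or its first derivatives. After an integration by parts they contribute at most
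$$
Cr^{-2}\int_{|t-t_1|<r}\int_{B(x_Q,4r)}|u_t|\lesssim\big(W_Q[u_t^2]/r\big)^{1/2}\le\big(R_Q/|I|\big)^{1/2} .
$$
Here we used the Cauchy--Schwarz inequality with the weight $|x-x'|/r$, whose inverse is locally integrable.

With Lemma \ref{rest} this gives \eqref{flux}, and integration over $I$ gives \eqref{flux2}. Inequality \eqref{ineq1} follows from \eqref{flux2}, \eqref{osc} and $2\pi p_r(t,x_Q)^2\le\int\omega_Q|\nabla u(t)|^2$.

For \eqref{ineq2}, choose times $t_1$, $t_2$ in the two components of $I\setminus I'$ and points $x_1,x_2\in B(x_Q,\eps r)$ such that
\begin{equation}\label{ends}
\int_{B(x_Q,4r)}|x-x_i|\big(|\partial u|^2+F\big)(t_i)\,dx\le\frac{2r}{\kappa|I|}\,W_Q[|\partial u|^2+F]\lesssim R_Q .
\end{equation}
Let $\bn$ be the direction of the line through $z_1=(t_1,x_1)$ and $z_2=(t_2,x_2)$. It is timelike for the constant Lorentzian metric $\mathbf g=\bA(x_Q)^{-1}$. Let $X(z)$ be the $\mathbf g$-orthogonal projection of $z-z_1$ onto $\bn^\perp$, and put $\mathcal L=\frac12\bA(\partial u,\partial u)-F$. Since $\operatorname{div}X=2$, equation \eqref{eq} gives
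$$
\partial_\mu\big(\bA^{\mu\nu}\partial_\nu u\,Xu-X^\mu\mathcal L\big)=\frac{(\bn u)^2}{|\mathbf g(\bn,\bn)|}+2F+O\big(r(|\partial u|^2+F)\big)
$$
on $[t_1,t_2]\times B(x_Q,4r)$. Integrate this identity against $\chi_Q$. As $X(z_i)=0$, the boundary terms are bounded by \eqref{ends}.

The spatial part of $X$ is $x-x_Q+O(\eps r)$ and its time component is $O(r)$. So, with $u_d$ the radial derivative about $x_Q$, the term containing $\nabla\chi_Q$ is
$$
\int_{t_1}^{t_2}\!\!\int\omega_Q\Big(u_d^2-\frac12|\nabla u|^2+O\big(\eps|\partial u|^2+\eps^{-1}u_t^2+F\big)\Big)\le\frac12\cE_Q+CR_Q .
$$
This proves \eqref{ineq2}.
\end{proof}

On pairs, define $Y(z,Q)=\frac12u(z)\,p_r(z)$. For a Moser function, $Y=1$.

\begin{lem}\label{sat}
After pruning,
\begin{equation}\label{equal}
p_Qf_Q=(4+o(1))F_Q,\qquad2\pi|I|p_Q^2=(4+o(1))F_Q,\qquad\cD_Q=o(F_Q).
\end{equation}
Moreover, $\int\phi(Q)(Y-1)\,d\PP=o(\sup|\phi|)$ for every function $\phi$ on the set of boxes.
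\end{lem}

\begin{proof}
Suppose that the annular regions defining $\cE_Q$ and $\cE_{Q'}$ meet, with $r_{Q'}\le r_Q$. By \eqref{iso}, $|x_{Q'}-x_Q|\le3\eps r_Q$. So $r_{Q'}\ge r_Q/5$, and $Q'=Q$ if the sizes are equal. Thus $\lambda\sum_{\cQ}1_{I_Q}\omega_Q\le1+C\eps$, and by \eqref{H3}
$$
\lambda\sum_{\cQ}\cE_Q\le M+o(1).
$$

By \eqref{psi}, $Y$ is bounded in $L^2(\PP)$. By \eqref{psi} and \eqref{R1}, the sum of $\lambda p_r(z)$ over the pairs containing a core point $z$ telescopes to $(1+o(1))u(z)$. Hence $\int Y\,d\PP=M+o(1)$.

On $Z_Q$ we have $u^2\le2\sigma/\kappa$. So \eqref{osc} and \eqref{FQ} give
\begin{equation}\label{Y}
Y=\tfrac12u\,p_Q+o(1)\quad\text{uniformly on }Z_Q .
\end{equation}
Sets of pairs of measure $o(1)$ contribute $o(1)$ to $\int Y\,d\PP$. We conclude that
$$
\lambda\sum_{\cQ}p_Qf_Q=M+o(1),\qquad\lambda\sum_{\cQ}4F_Q=M+o(1).
$$
The defects in \eqref{ineq1} and \eqref{ineq2}, as well as $\cD_Q$, are therefore negligible. With \eqref{flux2} this gives \eqref{equal}. The last assertion follows from $\int_{Z_Q}(Y-1)\,d\PP=\lambda(p_Qf_Q-4F_Q)+o(F_Q)=o(F_Q)$.
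\end{proof}

\subsection{Identification of the profile}

\begin{lem}\label{straight}
For $z$ outside a set of $\mu$-measure $o(1)$ we have, uniformly,
\begin{equation}\label{line}
\psi_z(\sigma)=u(z)\,\frac\sigma\alpha+o(\sqrt\alpha)\qquad\text{for }s\le\sigma\le\alpha .
\end{equation}
Moreover, $Y\to1$ in $\PP$-measure.
\end{lem}

\begin{proof}
Put $U(z,Q)=u(z)\psi_z(\sigma_Q)/(2\sigma_Q)$, which is bounded in $L^2(\PP)$ by \eqref{psi}. For a pair $(z,Q_0)$, summing over the pairs $(z,Q)$ with $Q\subsetneq Q_0$ and using \eqref{R1} gives
\begin{equation}\label{tel}
\lambda\sum_{Q\subsetneq Q_0}\big(Y(z,Q)-1\big)=\sigma_{Q_0}\big(1-U(z,Q_0)\big)+O(\alpha^{3/4}).
\end{equation}
Let $\psi_Q=\psi_{z_Q}(\sigma_Q)$. By \eqref{psi}, $|\psi_z(\sigma_Q)-\psi_Q|\le C/\eps$ on $Q$. Hence $U=u\psi_Q/(2\sigma_Q)+o(1)$ on $Z_Q$.

Fix $\beta>0$ and let $\mathcal G$ be the set of $Q\in\cQ$ with $\psi_Q^2\ge\beta\sigma_Q$. Given signs $\iota_{Q_0}$, define
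$$
\phi(Q)=\lambda\sum_{Q_0\in\mathcal G,\ Q_0\supsetneq Q}\frac{\iota_{Q_0}}{\sigma_{Q_0}} .
$$
The Hardy inequality in \eqref{psi} gives $|\phi|\le C/\beta$. By Lemma \ref{sat} and \eqref{tel},
$$
\int\iota_Q1_{\mathcal G}(Q)\,(1-U)\,d\PP=\int\phi\,(Y-1)\,d\PP+o(1)=o(1).
$$
Since the signs are arbitrary, $\sum_{\mathcal G}|4F_Q-f_Q\psi_Q/\sigma_Q|=o(1)$.

Let $\beta\to0$ slowly, prune, and compare with \eqref{equal}. For every $Q\in\cQ$, either $\psi_Q^2=o(\sigma_Q)$ or $\psi_Q=(1+o(1))\sigma_Qp_Q$. In view of \eqref{Y}, this means that on $Z_Q$
\begin{equation}\label{alt}
\psi_z(\sigma_Q)^2=o(\sigma_Q)\qquad\text{or}\qquad U=(1+o(1))Y+o(1).
\end{equation}

For $z$ outside a set of $\mu$-measure $o(1)$, this alternative holds for all but $o(\alpha)$ of the pairs $(z,Q)$. Take any sequence of such points, and put $\Psi(y)=\psi_z(\alpha y)/u(z)$ for $s/\alpha\le y\le1$. Then $U=\Psi(y)/y$, and $Y$ is the difference quotient of $\Psi$ between consecutive scales.

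The functions $\Psi$ are bounded in $H^1$. Each of their uniform limits satisfies $\Psi(1)=1$ by \eqref{R1}, and $y\Psi'=\Psi$ on $\{\Psi\ne0\}$ by \eqref{alt}. The only such function is $\Psi(y)=y$. This proves \eqref{line}. It follows that $U\to1$ in measure, and then that $Y\to1$ in measure by \eqref{alt}.
\end{proof}

We now remove from the sets $Z_Q$ pairs of total measure $o(1)$, so that \eqref{line} and $Y=1+o(1)$ hold uniformly on what is left. After pruning, Lemma \ref{rest}, \eqref{flux} and \eqref{equal} remain valid. With $\alpha_Q=2/p_Q^2$, we get from \eqref{Y} and \eqref{equal}
\begin{equation}\label{mass}
u=\frac{2+o(1)}{p_Q},\quad\alpha=(1+o(1))\alpha_Q\quad\text{on }Z_Q,\qquad F_Q=(\pi+o(1))\frac{|I|}{\alpha_Q} .
\end{equation}

\subsection{Persistence of the cores in time}

The last relation in \eqref{mass} says that a box contains one bubble on time average. It could still contain two bubbles half of the time and none otherwise. The bound on $\cD_Q$ excludes this.

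\begin{lem}\label{persist}
Fix $0<\beta<1/4$. Let $Q\in\cQ$ satisfy $\sigma_Q\le\alpha_Q/2$, and put $r'=e^{-(1-\beta)\alpha_Q}$. The set $I_Q^*$ of times within distance $r'$ of the time projection of $Z_Q$ has measure $(1-o(1))|I|$, uniformly in $Q$.
\end{lem}

\begin{proof}
Let $r'\le\rho\le r/20$ and $t_1\in\R$. Project $Z_Q\cap\{|t-t_1|\le2\rho\}$ along $\bn$ onto $\{t=t_1\}$, and mollify at scale $\rho$ the indicator function of the $3\rho$-neighborhood of the image. Extend the result to be constant along $\bn$. We get a function $\chi_{\rho,t_1}$ with derivatives of order $j$ bounded by $C\rho^{-j}$. In the slab $|t-t_1|\le\rho$, it equals $1$ where $\operatorname{dist}(z,Z_Q)\le\rho$ and $0$ where $\operatorname{dist}(z,Z_Q)\ge10\rho$. Set
$$
\Gamma_\rho(t_1)=\int f\,\varphi_\rho(t-t_1)\,\chi_{\rho,t_1}\,dz,\qquad\Xi=\int_{r'}^{r/20}\varphi_\rho*\Gamma_\rho\,\frac{d\rho}\rho .
$$

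Since $\varphi$ has mean zero, the test function in $\Gamma_\rho$ equals $\bn\zeta$, where $\zeta=\chi_{\rho,t_1}\int_{-\infty}^{t-t_1}\varphi_\rho$ is supported in the slab. Insert it in \eqref{eq}, freeze $\bA$ at $x_Q$, and integrate by parts so that only the derivative $\bn$ falls on $u$ in the main term. This gives
$$
|\Gamma_\rho(t_1)|\lesssim\rho^{-2}\int_{|t-t_1|\le\rho}\int_{N_\rho(t)}h,\qquad h=\big(|\bn u|+r|\partial u|\big)1_{I'\times B(x_Q,r)},
$$
where $N_\rho(t)=\{x:\operatorname{dist}((t,x),Z_Q)\le10\rho\}$.

By \eqref{R2} with $\beta/2$, and by \eqref{H1}, the set $N_\rho(t)$ has area at most $C\rho^2/\beta$. Hardy's inequality for the decreasing rearrangement of $h(t)$ therefore gives
$$
\int_{r'}^{r/20}\Big(\frac1\rho\int_{N_\rho(t)}h\Big)^2\frac{d\rho}\rho\le\frac C\beta\,\|h(t)\|_{L^2}^2 .
$$
By Plancherel's theorem and \eqref{equal},
\begin{equation}\label{Xi}
\|\Xi\|_{L^2}^2\le\int_{r'}^{r/20}\|\Gamma_\rho\|_{L^2}^2\frac{d\rho}\rho\le\frac C\beta\,(\cD_Q+R_Q)=o\big(|I|p_Q^2\big).
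\end{equation}

Now write $\Xi(t_2)=\int K(z,t_2)f(z)\,dz$. If $z\in Z_Q$, then $K=(\Phi_{r'}-\Phi_{r/20})(t_2-t)$ by \eqref{cald}. If $z$ is at distance $d$ from $Z_Q$, then $\|K(z,\cdot)\|_{L^1}\le C$. Indeed, the range $\rho\ge d$ is summed by \eqref{cald}, the range $\rho\le d/10$ contributes nothing, and the rest has bounded measure for $d\rho/\rho$. Also $K=0$ if $d>r/2$. So Lemma \ref{rest} gives
$$
\|\Xi-(\Phi_{r'}-\Phi_{r/20})*q_Q\|_{L^1}=o(|I||p_Q|).
$$
Together with \eqref{flux} and \eqref{Xi}, this yields
$$
\|\Phi_{r'}*q_Q-2\pi p_Q\|_{L^1(I)}=o(|I||p_Q|).
$$
As $\Phi_{r'}*q_Q$ vanishes outside $I_Q^*$, the lemma follows.
\end{proof}

We let $\beta\to0$ slowly in this lemma. For $t\in I_Q^*$, choose a point of $Z_Q$ whose time is within $r'$ of $t$, and let $x\in D_0$ be its position. By \eqref{psi}, \eqref{line} and \eqref{mass},
\begin{equation}\label{fixed}
\psi_{(t,x)}(\sigma)=p_Q\,\sigma+o(\sqrt{\alpha_Q})\qquad\text{for }s\le\sigma\le\alpha_Q .
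\end{equation}
We call $\mo=\operatorname{sgn}(p_Q)\,\mo_{\alpha_Q}(\cdot-x)$ the bubble of $Q$ at time $t$.

\subsection{Orthogonality and end of the proof}

\begin{proof}[Proof of Proposition \ref{heart}]
Fix a small $\eta>0$. Let $\cQ_\eta$ be the set of $Q\in\cQ$ with $\sigma_Q\le\eta\alpha_Q/2$, and put
$$
\mathcal N(t)=\frac2\eta\sum_{Q\in\cQ_\eta}\frac\lambda{\alpha_Q}\,1_{I_Q^*}(t).
$$
The pairs with $\sigma\le(1+o(1))\eta\alpha/2$ have measure $\eta M/2+o(1)$. So \eqref{mass} and Lemma \ref{persist} give
\begin{equation}\label{count}
4\pi\int\mathcal N(t)\,dt=M+o(1).
\end{equation}

Fix $t$, and consider the bubbles at time $t$ of the boxes $Q\in\cQ_\eta$ with $t\in I_Q^*$. For the Dirichlet product on $D$, a direct computation and \eqref{fixed} give
$$
\langle\mo,\mo\rangle=4\pi+o(1),\qquad\langle u(t),\mo\rangle=4\pi+o(1),\qquad|\langle\mo,\mo'\rangle|=4\pi\Theta+o(1).
$$
Hence a family of $N$ bubbles with $\Theta\le\eta$ for any two of them satisfies
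\begin{equation}\label{bessel}
\Big\|\nabla\Big(u(t)-\sum\mo\Big)\Big\|_{L^2(D)}^2\le\|\nabla u(t)\|_{L^2(D)}^2-4\pi N+(4\pi\eta+o(1))N^2 .
\end{equation}
Applied to subfamilies, this shows that $N\le C$ when $\eta$ is small, with $C$ independent of $\eta$.

Choose a maximal such family. Each bubble $(x,\alpha_Q)$ has $\Theta>\eta$ with some member $(x',\alpha_{Q'})$. By \eqref{psi}, the two means at $\sigma=\eta\sqrt{\alpha_Q\alpha_{Q'}}$ differ by $O(1)$, so \eqref{fixed} gives $p_{Q'}=(1+o(1))p_Q$. Thus
$$
\alpha_{Q'}=(1+o(1))\alpha_Q,\qquad|x-x'|\le e^{-(\eta-o(1))\alpha_Q}<\kappa r_Q .
$$
Since $x$ comes from a central pair, $Q$ contains $(t,x')$. So each member accounts for at most one box of each size, with $\sigma_Q\le(1+o(1))\eta\alpha_{Q'}/2$. It follows that $\mathcal N(t)\le N+o(1)$.

The left side of \eqref{bessel} is therefore at most
$$
\|\nabla u(t)\|_{L^2(D)}^2-4\pi\mathcal N(t)+C\eta+o(1).
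$$
The function $\mathcal N$ is bounded and supported within distance $o(1)$ of $[0,1]$. By \eqref{H3} and \eqref{count}, the integral of the last expression over $[0,1]$ is at most $C\eta+o(1)$. We conclude by Chebyshev's inequality, letting $\eta\to0$ slowly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We return to the coordinates $(t,x)$ of the cone. For each $s$ in our set of integers, keep the times of $[e^{-s},e^{1-s}]$ at which both \eqref{good} and Proposition \ref{heart} hold. These times form a set of logarithmic density one.

Let $t_n\to0$ in this set, and let $x_n^j$ be the centers of the bubbles. After extraction, $N$ and the signs are constant, and $y_n^j=x_n^j/t_n\to y^j$ with $|y^j|\le1-\delta$.

The differential at $y$ of the map to the Poincar\'e disc is a positive multiple of $L_y$. So the $j$-th bubble of Proposition \ref{heart} and the function $\mo_{\alpha_n^j}(L_{y_n^j}(x-x_n^j))$ have gradients which differ by $O\big(t_n^{-1}(\alpha_n^j)^{-1/2}\big)$, except on a set where $\int|x-x_n^j|^{-2}dx=O(s)$. Since $s=o(\alpha_n^j)$, the difference tends to $0$ in $L^2$. For the same reason, the gradient of the second function concentrates in $|x-x_n^j|=o(t_n)$. We may also replace $L_{y_n^j}$ by $L_{y^j}$.

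By Lemma \ref{norad}, no energy is left in $\{|y|>1-\delta/2\}$. By \eqref{good}, $a_t=-y\cdot\nabla a+o(1)$ in $L^2$. Finally, $a$ and the bubbles tend to $0$ in $L^2$. Therefore
$$
\vec a(t_n)=\sum_{j=1}^N\iota_j\,\vec\mo_{\alpha_n^j,y^j}(\cdot-x_n^j)+o(1)\quad\text{in }H^1\times L^2,
$$
and $N\ge1$ by \eqref{conc}.

We now undo the time reversal, which gives the velocities $\ell_j=-y^j$. We intersect the sets of times obtained for the points of $\Sigma$. This proves \eqref{dec}, and $\Theta\to0$ gives \eqref{orth} after extraction.

By \eqref{good}, the potential energies of $u(t_n)$ and $v(t_n)$ differ by $o(1)$. The bubbles tend weakly to $0$ and are asymptotically orthogonal, and each has free energy $2\pi(1-|\ell_j|^2)^{-1/2}$. This proves \eqref{quant}.
\end{proof}

\section{Appendix}

\subsection{Appendix A: Two auxiliary estimates}

The first estimate is a version of the improved Trudinger--Moser inequality of \cite{St}.

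\begin{lem}\label{aniso}
Let $0<4\eps\le t$, and let $\phi\in H^1(\R^2)$ vanish for $r\ge t$. With norms taken in $L^2(t-\eps<r<t)$, assume that
$$
\|\partial_r\phi\|\big(\|r^{-1}\partial_\theta\phi\|+\eps t^{-1}\|\partial_r\phi\|\big)\le\eta .
$$
Then $\int_{t-\eps<r<t}e^{c\phi^2/\eta}dx\le Ct\eps$, where $c$ and $C$ are absolute constants.
\end{lem}

\begin{proof}
Use the coordinates $(r,t\theta)$, reflect $\phi$ across $r=t-\eps$, and cut it off in $\theta$. Since $\|\phi\|\lesssim\eps\|\partial_r\phi\|$, we obtain a function $\tilde\phi$ on $\R^2$ with $\|\partial_1\tilde\phi\|\|\partial_2\tilde\phi\|\lesssim\eta$, whose support has area $O(t\eps)$. After a linear change of variables of determinant one, $\|\nabla\tilde\phi\|^2\lesssim\eta$. Then $\|\tilde\phi\|^2\lesssim t\eps\eta$, and we apply \eqref{TM}.
\end{proof}

The second is a standard form of local energy decay.

\begin{lem}\label{led}
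If $v$ has finite energy data and $\Box v\in L^1((0,t_0);L^2)$, then $|\partial v|^2/t$ is integrable on $\{|x|<\gamma t,\ t<t_0\}$ for every $\gamma<1$.
\end{lem}

\begin{proof}
Let $T_kh$ be the restriction of $2^{-k/2}e^{\pm it|D|}h$ to $\{2^k<t<2^{k+1},\ |x|<\gamma t\}$. These operators are uniformly bounded from $L^2_x$ to $L^2_{t,x}$. For $\gamma'<1$, the kernel of $e^{\pm it|D|}$ is $O(t^{-2})$ on $\{|x|\le\gamma'|t|\}$. Hence $\|T_kT_l^*\|\lesssim2^{-|k-l|}$, and Schur's test gives $\sum_k\|T_kh\|^2\lesssim\|h\|^2$. We conclude by Duhamel's formula.
\end{proof}

\subsection{Appendix B: An example}

We check that some solution satisfies the hypothesis of Theorem \ref{main}. We use the classical device of treating $r$ as the evolution variable, with time reversed as before.

Let $\zeta$ be a cut-off equal to $1$ on $(-\infty,6/7]$ and to $0$ on $[7/8,\infty)$. For small $\eps\ge0$, let $W(z)$ solve
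$$
W''=4(1-\eps W)\,\zeta(\eps W)\,e^{2z-2W+\eps W^2},\qquad W=O(e^{2z})\ \text{ as }z\to-\infty .
$$
For $\eps=0$, $W=\log(1+e^{2z})$. By convexity and continuous dependence, $W\ge1.9z-C$, so $W''\le Ce^{-z/8}$ for $z\ge0$. Differentiating the equation, we see that all derivatives of $W$ in $(\eps,z)$ are $O(1+z_+)$. We also see that $W=w_1z+w_0+O(e^{-z/8})$, with $w_0$, $w_1$ smooth in $\eps$ and $w_1(0)=2$. The error vanishes where $\eps W\ge7/8$.

Let $A(t)$ be smooth and large for $t>0$, equal to $e^{1/t}$ near $0$ and constant for $t\ge1$. Put $\sigma=-\log r$, $\eps=A^{-2}$, $z=A^2/2+\log(A/2)-\sigma$, and
$$
u_0=A-W/A\quad(t>0),\qquad u_0=0\quad(t\le0).
$$
For $t>0$ we have $-\Delta u_0=\zeta(\eps W)u_0e^{u_0^2}$.

If $\sigma\le A^2/20$, then $Au_0=w_1(\sigma-\log A)+w_2(\eps)$ with $w_2$ smooth. If $\sigma\ge A^2/20$, all powers of $A$ are bounded by powers of $\sigma$. In both cases $|\partial_t^ku_0|\le C_k\sigma^{C_k}$ for $r\le r_0$, with $r_0$ small. Where $\zeta\ne1$ we have $u_0^2\le2\sigma/7+C$. Since $8e^{2z}(1+e^{2z})^{-2}\le2$, we obtain for $\mathcal R=\Box u_0-g(u_0)$
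$$
|\partial_t^k\mathcal R|\le C_kr^{-1/3},\qquad r^2|g'(u_0)|\le2.1,\qquad r^2|g^{(k)}(u_0+O(r))|\le C_k\sigma^{C_k}.
$$

With a cut-off $\chi(t)$ equal to $1$ on $[-1,1]$, we now solve
$$
(r\partial_r)^2\phi-r^2\partial_t^2\phi=r^2\big(\chi\mathcal R-g(u_0+\phi)+g(u_0)\big),\qquad t\in\R,\ 0<r\le r_0 .
$$
The solution of $(r\partial_r)^2k+\xi^2r^2k=0$ with $k=0$ and $r\partial_rk=1$ at $r=r'$ satisfies $|k|\le\log(r/r')$ for $r\ge r'$. Indeed, it is concave in $\log r$ up to its first critical point, and $k^2+(\partial_rk/\xi)^2$ is nonincreasing. So, by Fourier transform in $t$, the operator on the left has a right inverse of norm at most $\nu^{-2}$ for $\|\phi\|_\nu=\sup_rr^{-\nu}\|\phi(\cdot,r)\|_{L^2_t}$.

Choose a strictly decreasing sequence $\nu_k\in(3/2,5/3)$. Then $2.1\,\nu_k^{-2}<0.95$, and the gaps between the $\nu_k$ absorb the powers of $\sigma$. For $r_0$ small, Picard iteration therefore converges in the ball $\|\phi\|_{\nu_0}+\|\partial_t\phi\|_{\nu_1}\le1$. By induction on $k$, the norms $\|\partial_t^k\phi\|_{\nu_k}$ of the iterates stay bounded. By the equation, $\phi$, $\partial_t\phi$ and $r\partial_r\phi$ are $O(r^{3/2})$.

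Thus $u=u_0+\phi$ is smooth for $r>0$, and it is a $C^1$ solution of \eqref{NLW} in $\{0<t<1,\ r<r_0\}$. It is bounded in the energy norm. As $t\to0$, we have $u_0(t)\to0$ pointwise for $r>0$, while
$$
\|\nabla u_0(t)\|_{L^2(B_{r_0})}^2=2\pi A^{-2}\int W'^2dz\to4\pi .
$$
So $\vec u(t)$ has no strong limit.

Finally, cut off $\vec u(t_1)$ near $r=r_0/2$, with $t_1$ small, and solve towards $t=0$. By finite speed of propagation, the solution equals $u$ near the origin and stays regular elsewhere up to $t=0$. After reversing time, it satisfies the hypothesis of Theorem \ref{main}.

\begin{thebibliography}{99}

\bibitem{AT} S. Adachi and K. Tanaka, {\em Trudinger type inequalities in $\R^N$ and their best exponents}, Proc. Amer. Math. Soc. {\bf 128} (2000), 2051--2057.

\bibitem{AS} Adimurthi and M. Struwe, {\em Global compactness properties of semilinear elliptic equations with critical exponential growth}, J. Funct. Anal. {\bf 175} (2000), 125--167.

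\bibitem{BMM1} H. Bahouri, M. Majdoub and N. Masmoudi, {\em On the lack of compactness in the 2D critical Sobolev embedding}, J. Funct. Anal. {\bf 260} (2011), 208--252.

\bibitem{BMM2} H. Bahouri, M. Majdoub and N. Masmoudi, {\em Lack of compactness in the 2D critical Sobolev embedding, the general case}, J. Math. Pures Appl. {\bf 101} (2014), 415--457.

\bibitem{CHS} X. Chen, J. Holmer and S. Shen, {\em Radiation and persistent shape dynamics for the five-dimensional energy-critical nonlinear wave equation}, arXiv:2611.17243.

\bibitem{CT} D. G. Costa and C. Tintarev, {\em Concentration profiles for the Trudinger--Moser functional are shaped like toy pyramids}, J. Funct. Anal. {\bf 266} (2014), 676--692.

\bibitem{Dr} O. Druet, {\em Multibumps analysis in dimension 2: quantification of blow-up levels}, Duke Math. J. {\bf 132} (2006), 217--269.

\bibitem{DJKM} T. Duyckaerts, H. Jia, C. Kenig and F. Merle, {\em Soliton resolution along a sequence of times for the focusing energy critical wave equation}, Geom. Funct. Anal. {\bf 27} (2017), 798--862.

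\bibitem{DKM} T. Duyckaerts, C. Kenig and F. Merle, {\em Classification of radial solutions of the focusing, energy-critical wave equation}, Camb. J. Math. {\bf 1} (2013), 75--144.

\bibitem{Gr} R. Grinis, {\em Quantization of time-like energy for wave maps into spheres}, Comm. Math. Phys. {\bf 352} (2017), 641--702.

\bibitem{IMM1} S. Ibrahim, M. Majdoub and N. Masmoudi, {\em Global solutions for a semilinear, two-dimensional Klein--Gordon equation with exponential-type nonlinearity}, Comm. Pure Appl. Math. {\bf 59} (2006), 1639--1658.

\bibitem{IMM2} S. Ibrahim, M. Majdoub and N. Masmoudi, {\em Well- and ill-posedness issues for energy supercritical waves}, Anal. PDE {\bf 4} (2011), 341--367.

\bibitem{IMMN} S. Ibrahim, M. Majdoub, N. Masmoudi and K. Nakanishi, {\em Scattering for the two-dimensional energy-critical wave equation}, Duke Math. J. {\bf 150} (2009), 287--329.

\bibitem{IMN} S. Ibrahim, N. Masmoudi and K. Nakanishi, {\em Scattering threshold for the focusing nonlinear Klein--Gordon equation}, Anal. PDE {\bf 4} (2011), 405--460.

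\bibitem{JL} J. Jendrej and A. Lawrie, {\em Soliton resolution for the energy-critical nonlinear wave equation in the radial case}, Ann. PDE {\bf 9} (2023).

\bibitem{LRS} T. Lamm, F. Robert and M. Struwe, {\em The heat flow with a critical exponential nonlinearity}, J. Funct. Anal. {\bf 257} (2009), 2951--2998.

\bibitem{Ma} M. Majdoub, {\em Bound states at Trudinger--Moser growth: obstructions, pairing and bubbling}, arXiv:2611.01575.

\bibitem{M} J. Moser, {\em A sharp form of an inequality by N. Trudinger}, Indiana Univ. Math. J. {\bf 20} (1971), 1077--1092.

\bibitem{STa} J. Sterbenz and D. Tataru, {\em Regularity of wave-maps in dimension $2+1$}, Comm. Math. Phys. {\bf 298} (2010), 231--264.

\bibitem{St} M. Struwe, {\em The critical nonlinear wave equation in two space dimensions}, J. Eur. Math. Soc. {\bf 15} (2013), 1805--1823.

\end{thebibliography}
\end{document}
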